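\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.6cm]{geometry}
\def\R{{\bf R}}\def\C{{\bf C}}\def\Z{{\bf Z}}\def\N{{\bf N}}\def\Q{{\bf Q}}\def\F{{\bf F}}
\def\A{{\mathcal A}}\def\HH{{\mathcal H}}\def\Spec{{\mathcal S}}\def\LL{{\mathcal L}}
\def\ep{\epsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Index gaps and stability of closed characteristics]{Index gaps and stability of closed characteristics on star-shaped hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
{\it We study compact star-shaped hypersurfaces in $\R^{2n}$ carrying finitely many simple closed characteristics. Firstly, if a single integer $j\ge2$ is missed by the index intervals of the closed characteristics, then none of them is hyperbolic, and no strongly non-degenerate one is locally maximal. Secondly, on a non-degenerate hypersurface in $\R^6$ missing one index $j\ge3$, all closed characteristics are irrationally elliptic. This proves the non-degenerate case of a conjecture of Wang, Hu and Long in $\R^6$. Lastly, if $n$ is missed, then no homologically visible closed characteristic, degenerate or not, is locally maximal. These results rest on a monotonicity theorem for the Morse type numbers, which needs no index or non-degeneracy assumption.}
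\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Sigma\subset\R^{2n}$, $n\ge2$, be a smooth compact hypersurface which meets every ray from the origin once and transversally. The standard Liouville form restricts to a contact form on $\Sigma$, and the closed orbits of its Reeb flow, taken up to time shift, are the {\it closed characteristics}. Each is an iterate $x^m$ of a {\it simple} one. We write $\A(x)$ for the period of $x$, $P_x\in{\rm Sp}(2n-2)$ for its linearized Poincar\'e map, $\mu_\pm(x)$ for its upper and lower Conley-Zehnder indices, and $\hat\mu(x)$ for its mean index.

We call $x$ {\it non-degenerate} if $P_x-I$ is invertible, and then write $\mu(x)=\mu_\pm(x)$. Such an $x$ is {\it good} if $\mu(x)$ has the parity of the index of the underlying simple orbit. If all iterates of $x$ are non-degenerate, $x$ is {\it strongly non-degenerate}. The hypersurface is {\it non-degenerate} if every $x$ is, and {\it dynamically convex} if $\mu_-(x)\ge n+1$ for every $x$.

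A closed characteristic is {\it elliptic} or {\it hyperbolic} when the spectrum of $P_x$ is contained in, or disjoint from, the unit circle. It is {\it irrationally elliptic} when $P_x$ is symplectically conjugate to a direct sum of irrational rotations. It is {\it locally maximal} when its image is the largest invariant subset of some neighborhood, as is the case for hyperbolic orbits.

Suppose that the number of simple closed characteristics is finite. Wang, Hu and Long \cite{WHL07} conjectured, for convex $\Sigma$, that all of them are then irrationally elliptic, and proved this in $\R^4$. In higher dimensions even hyperbolic orbits have been excluded only under lower bounds on the indices of all orbits with $\hat\mu>0$. Let $m_1(x)$ be the algebraic multiplicity of $1$ as an eigenvalue of $P_x$. \c{C}ineli, Ginzburg, G\"urel and Mazzucchelli \cite{CGGM26} assumed $\mu_-(x)\ge\max\{3,2+m_1(x)/2\}$. For $n\ge3$, Duan and Qi \cite{DQ26} replaced this bound by its minimum with $n$. Locally maximal orbits were excluded under the stronger bound $\mu_-\ge n+1$, in \cite{CGGM26} for non-degenerate $\Sigma$, and in \cite{DQ26} when the orbit itself is strongly non-degenerate.

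Our first result replaces all these bounds by the omission of one value. Call an integer $j$ an {\it index gap} of $\Sigma$ if no closed characteristic $x$ with $\hat\mu(x)>0$ satisfies $\mu_-(x)\le j\le\mu_+(x)$.

\begin{thm}\label{T1}
Let $\Sigma\subset\R^{2n}$ have finitely many simple closed characteristics and an index gap $j\ge2$. Then no closed characteristic is hyperbolic. More generally, no simple closed characteristic is both strongly non-degenerate and locally maximal.
\end{thm}

\begin{rem}
Each of the bounds above makes $2$ an index gap. Hence Theorem \ref{T1} contains Theorems A and B of \cite{CGGM26} and Theorems 1.1 and 1.6 of \cite{DQ26}. In particular, $\mu_-\ge3$ suffices for both conclusions, in every dimension and however degenerate the other orbits are.
\end{rem}

Next let $\Sigma\subset\R^6$ be non-degenerate with finitely many simple closed characteristics. Three elliptic ones were found by Liu and Ou \cite{LO26} for convex $\Sigma$, and in \cite{DQ26} when there are exactly three simple orbits, none of index $1$. Then \c{C}ineli, Ginzburg and G\"urel \cite{CGG26b} proved that under dynamical convexity there are exactly three, all elliptic. Each of these works gives only two irrationally elliptic orbits. The third may have a Jordan block, which the indices of its iterates do not detect. We exclude this.

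\begin{thm}\label{T2}
Let $\Sigma\subset\R^6$ be non-degenerate with finitely many simple closed characteristics. Suppose that for some integer $j\ge3$ no good closed characteristic has index $j$. Then there are exactly three simple closed characteristics, and all three are irrationally elliptic.
\end{thm}

The hypothesis holds for dynamically convex $\Sigma$, so the conjecture of \cite{WHL07} is true for non-degenerate strictly convex hypersurfaces in $\R^6$. It also holds in the setting of Theorem 1.3 of \cite{DQ26}, where all indices are shown to be even.

We turn to degenerate orbits. Let $\kappa_j(x)$ be the rational critical type number of $x$ in degree $j$, defined in Section 2.2, and call $x$ {\it visible} if some $\kappa_j(x)\neq0$. A non-degenerate $x$ is visible exactly when it is good.

\begin{thm}\label{T3}
Let $\Sigma\subset\R^{2n}$ have finitely many simple closed characteristics, and let $n$ be an index gap, for example let $\Sigma$ be dynamically convex. Then no visible closed characteristic is locally maximal.
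\end{thm}

The common ingredient concerns the Morse type numbers $M_j=\sum_x\kappa_j(x)$, where the sum is over all closed characteristics. For non-degenerate $\Sigma$, $M_j$ counts the good ones of index $j$.

\begin{thm}\label{T4}
Let $\Sigma\subset\R^{2n}$ have finitely many simple closed characteristics.

{\rm(i)} Every visible closed characteristic has positive mean index. So each $M_j$ is finite.

{\rm(ii)} $M_j\le M_{j+2}$ for all $j$, with equality for $j\ge n$, and $M_{n+1}=M_n+1$.

{\rm(iii)} If $M_j=0$, then $M_i=0$ for all $i\le\min\{j,n\}$.

{\rm(iv)} If $\Sigma$ is non-degenerate and $M_j=0$ for one $j\ge n$, then $\Sigma$ is dynamically convex.
\end{thm}

For non-degenerate $\Sigma$, negative mean indices were excluded in Theorem B of \cite{CGG26a}. Part (i) also treats mean index zero and degenerate orbits. Part (iv) reduces the dynamical convexity conjecture of \cite{CGG26a} to finding one missing index $j\ge n$.

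\begin{rem}
We do not prove that an index gap $j\ge2$ always exists, so non-hyperbolicity with no index assumption remains open. Theorem \ref{T3} says nothing about an orbit all of whose iterates are invisible.
\end{rem}

The starting point is the method of \cite{CGG24}, which builds on \cite{S22}. By the Smith inequality and a uniform bound on the lifetime of homology classes, the filtered homology mod $p$ has maximal dimension on long action intervals, and index recurrence is applied there. We add two facts about these intervals (Lemma \ref{smith}): the circle action induces the zero operator on homology, and attaching only some of the orbits of a given action cannot lower the dimension.

We work with a finite dimensional homogeneous model, in the spirit of \cite{G90,A22a,A22b}, where classical Smith theory applies. In it we prove a homological form of the crossing energy theorem of \cite{CGGM26}. The Jordan block is treated by touching $\Sigma$ from one side with a hypersurface on which the same orbit is hyperbolic.

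\section{Sublevel homology}

Let $H$ be the $2$-homogeneous function with $H^{-1}(1)=\Sigma$. Fix $h,L>0$ such that $H\ge h|\cdot|^2$ and $\nabla H$ is $L$-Lipschitz. The Reeb flow is $\dot x=J\nabla H(x)$, where $J=\sqrt{-1}$ on $\R^{2n}=\C^n$. The set $\Spec$ of periods is closed and nowhere dense, and we call $t>0$ {\it regular} if $t\notin\Spec$. Homology has coefficients in a field $\F$ unless stated otherwise.

\subsection{Saddle point reduction}
For a continuous positive function $\rho$ on $S^1=\R/\Z$, put
$$A_\rho(x)=\frac12\int_{S^1}\langle-J\dot x,x\rangle-\int_{S^1}\rho H(x),\qquad x\in H^{1/2}(S^1,\C^n).$$
In terms of Fourier coefficients, the first term is $\pi\sum_j j|x_j|^2$. Let $E_N$ be the span of the modes $|j|\le N$, where $N+1\ge L\max\rho$. For $w\in E_N$, the functional $A_\rho(w+\cdot)$ is uniformly convex in the modes $j>N$ and uniformly concave in the modes $j<-N$. Let $y_\rho(w)$ be its unique saddle point and $G_\rho(w)$ the min-max value. This is the reduction of \cite{AZ80}, see also Chapter 4 of \cite{L02}. The function $G_\rho$ is $C^{1,1}$, $2$-homogeneous and non-increasing in $\rho H$, and
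\begin{equation}\label{grad}
\nabla G_\rho(w)=-J\dot x-\rho\nabla H(x)\in E_N,\qquad x=w+y_\rho(w).
\end{equation}
Its non-zero critical points correspond to rescaled and reparametrized closed characteristics of period $\int\rho$. Near them $G_\rho$ is smooth, because these loops avoid the origin. Set
$$X_\rho=\{w\in E_N\mid \|w\|_2=1,\ G_\rho(w)\le0\}.$$
By Euler's identity, $0$ is a regular value of $G_\rho$ on the unit sphere when $\int\rho\notin\Spec$.

For constant $\rho=t$ everything is $S^1$-invariant, and $\partial_tG_t(w)=-\int H(x)<0$. So $G_{\tau(w)}(w)=0$ defines a $0$-homogeneous function $\tau$, which we extend by constants outside the allowed range of $t$, and $X_t=\{\tau\le t\}$ in the unit sphere. Each closed characteristic $x$ gives a critical circle $Z_x$ of $\tau$ with value $\A(x)$, and there are no others.

The linearized flow of $H$ along $x$ is the sum of the linearized Reeb flow and the identity of the plane spanned by $x,\dot x$. By Theorem 6.1.1 of \cite{L02}, $Z_x$ therefore has Morse index $\mu_-(x)+n(2N+1)-1$ and transverse nullity $\mu_+(x)-\mu_-(x)$. {\it We lower all homological degrees by $n(2N+1)-1$.}

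\subsection{Filtered and local homology}
For regular $t$ put $\HH^t_*=\tilde H_*(X_t)$. For small $t$, deforming $H$ to $|\cdot|^2$ shows that $X_t$ is homotopy equivalent to the sphere of the modes $-N\le j\le0$. Hence
\begin{equation}\label{small}
\HH^t_*\ \mbox{is one dimensional and lies in degree $n$, for small $t>0$.}
\end{equation}

Let $x$ have period $c$ and multiplicity $k$, and let $Z_x$ be isolated. Put $\HH_*(x)=H_*(X_c,X_c\setminus Z_x)$. Let $K_*(x)$ be the critical group of $\tau$ restricted to a $\Z_k$-invariant disc transverse to $Z_x$. The rotation $\gamma$ by $1/k$ acts on it, and we set $\kappa_j(x)=\dim\ker(\gamma-1|K_j(x))$. In Section 1 we took $\F=\Q$, and visibility and the $M_j$ always refer to this case.

Raising $N$ adds variables in which the new $G_t$ is uniformly convex or concave, with the old $G_t$ as saddle value. This suspends $X_t$ and the local pairs by the new negative modes, on which $S^1$ preserves the orientation. So these graded groups do not depend on $N$. Each argument below involves a bounded range of $t$, and $N$ is taken large for that range.

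For an $S^1$-pair, let $\Delta:H_j\to H_{j+1}$ send $\xi$ to the image of $[S^1]\times\xi$ under the action map. Up to sign, $\Delta$ commutes with the maps in the long exact sequences. The next proposition is Gromoll-Meyer theory, cf. Section 3 of \cite{WHL07} and Section 4 of \cite{LLW14}.

\begin{pro}\label{local}
{\rm(i)} $\dim\HH_j(x)=\kappa_j(x)+\kappa_{j-1}(x)$, and $\kappa_j(x)=0$ unless $\mu_-(x)\le j\le\mu_+(x)$.

{\rm(ii)} If $k$ is invertible in $\F$, then $\Delta:\HH_j(x)\to\HH_{j+1}(x)$ has rank $\kappa_j(x)$.

{\rm(iii)} For non-degenerate $x$, $\kappa_{\mu(x)}(x)$ is $1$ if $x$ is good or ${\rm char}\,\F=2$, and $0$ otherwise.

{\rm(iv)} Let $z$ be simple with isolated iterates. Let $Q$ be an even multiple of the orders of all roots of unity in the spectrum of $P_z$. Then the integral group $K_{*+\mu_-(z^k)}(z^k)$, with the action of $\gamma$, depends only on $\gcd(k,Q)$.
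\end{pro}

\begin{proof}
The local pair at $Z_x$ is the mapping torus of $\gamma$ on the local pair of the transverse disc. The Wang sequence gives the formula in (i). If $k$ is invertible, the transfer gives $\HH_*(x)=H_*(S^1)\otimes K_*(x)^\gamma$, and (ii) follows.

By the equivariant splitting lemma, $K_*(z^k)$ is the critical group of the degenerate part of $\tau$, shifted by $\mu_-(z^k)$ and twisted by the determinant of $\gamma$ on the negative space. This determinant is $(-1)^{\mu_-(z^k)-\mu_-(z)}$, which by Bott's formula depends only on the parity of $k$. This gives (iii) and the rest of (i). If $l=\gcd(k,Q)$, then $k\equiv l$ mod $2$ and $z^k$, $z^l$ have equal nullity. So the degenerate part for $z^k$ lies in the fixed set of $\Z_{k/l}$, where it is a positive multiple of that for $z^l$. This gives (iv).
\end{proof}

Suppose the simple closed characteristics are finite in number. For $c\in\Spec$, let $c^\pm$ denote regular values just above and below $c$. By Morse theory for isolated critical orbits (Chapter I of \cite{C93}),
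\begin{equation}\label{morse}
\tilde H_*(X_c)\cong\HH^{c^+}_*,\qquad H_*(X_{c^+},X_{c^-})\cong\bigoplus_{\A(x)=c}\HH_*(x).
\end{equation}
Each $\HH_*(x)$ has Euler characteristic $0$, so each $\HH^t_*$ has Euler characteristic $(-1)^n$.

We can also attach only a subset $\LL$ of the orbits of period $c$. Take an invariant bump function $\chi$ which equals $1$ near the circles $Z_x$, $x\in\LL$, and is supported close to them. For small $\eta>0$ put $Y_\LL=\{\tau-\eta\chi\le c-\eta/2\}$. Then $X_{c^-}\subset Y_\LL\subset X_{c^+}$, and
\begin{equation}\label{partial}
H_*(Y_\LL,X_{c^-})\cong\bigoplus_{x\in\LL}\HH_*(x),\qquad H_*(X_{c^+},Y_\LL)\cong\bigoplus_{\A(x)=c,\ x\notin\LL}\HH_*(x).
\end{equation}

The next lemma is the analogue of the bound on bar lengths in symplectic homology, which is due to Irie, see \cite{GS18}.

\begin{lem}\label{bars}
There is $C_0>0$ such that, for regular $t'\ge t+C_0$ and large $N$, the inclusion $X_t\subset X_{t'}$ is null-homotopic.
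\end{lem}

\begin{proof}
Take an integer $m\ge tL$, a unit vector $v\in\C^n$, and the shifted Fej\'er kernel
$$\beta(\phi)=\sum_{|j|<m}(1-|j|/m)\,e^{2\pi(m+j)\phi J}v .$$
Then $\|\beta\|_1=1$, $\|\beta\|_2^2\ge2m/3$ and $\frac12\int\langle-J\dot\beta,\beta\rangle=\pi m\|\beta\|_2^2$. By Bernstein's inequality, $g=|\beta|+|\dot\beta|/m$ satisfies $\int g\le1+4\pi<14$. Put $C_0=98/h$, and choose $\rho\ge t+7g/h$ with $\int\rho=t'$.

Let $\theta\ge0$ and $x'=x+\theta\beta$. Since $H(x)-H(x')\le L\theta|\beta||x'|+L\theta^2|\beta|^2/2$, we get
\begin{align*}
A_\rho(x')-A_t(x)&\le\int g\,(m\theta|x'|-7|x'|^2)-(\pi-\tfrac12)m\theta^2\|\beta\|_2^2\\
&\le\frac{m^2\theta^2}{28}\int g-m^2\theta^2\le-\frac{m^2\theta^2}2 .
\end{align*}
As $\beta\in E_N$, taking min-max values gives $G_\rho(w+\theta\beta)\le G_t(w)-m^2\theta^2/2$. Thus for $w\in X_t$ and $0<\theta\le1$ the vector $(1-\theta)w+\theta\beta$ has $G_\rho<0$, and in particular is non-zero. Its normalization contracts $X_t$ inside $X_\rho$.

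The weights $(1-\theta)\rho+\theta t'$ are at least $t$ and have the regular integral $t'$. So they give an isotopy from $X_\rho$ to $X_{t'}$ through sets containing $X_t$.
\end{proof}

\begin{lem}\label{smith}
Let $\F=\F_p$. Suppose $D_p=\max_t\dim\HH^t_*$ is finite, and is attained on an open interval $I$ of regular values. Let $q\ge1$, and let $s\le t$ be regular values in $p^qI$.

{\rm(i)} Every invariant compact submanifold with boundary $Y$ such that $X_s\subset Y\subset X_t$ satisfies $\dim\tilde H_*(Y)\ge D_p$. In particular $\dim\HH^t_*=D_p$.

{\rm(ii)} $\Delta=0$ on $\HH^t_*$.
\end{lem}

\begin{proof}
We use Chapters III and VII of \cite{B72}. Since $A_t(x(m\,\cdot))=mA_{t/m}(x)$, the fixed set of $\Z_m$ in $X_t$ is $X_{t/m}$, with $N$ replaced by $\lfloor N/m\rfloor$. So the fixed set of $\Z_{p^q}$ in $Y$ lies between $X_{s/p^q}$ and $X_{t/p^q}$. The inclusion of these two sets is a homotopy equivalence. Hence the reduced homology of this fixed set has dimension at least $D_p$, and the Smith inequality gives (i).

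For (ii), let $\mathcal M$ be the $S^1$-equivariant cohomology of $X_t$ relative to a constant loop. It is a finitely generated graded $\F_p[u]$-module, where $\deg u=2$. The Gysin sequence gives
$$\dim\HH^t_*=\dim{\rm coker}\,u+\dim\ker u={\rm rank}\,\mathcal M+2\dim\ker u.$$
The Borel construction for $\Z_p$ is a circle bundle over that for $S^1$, with Euler class $pu=0$. So for large $j$ the group $\tilde H^j_{\Z_p}(X_t)$ has dimension $\dim\mathcal M^j+\dim\mathcal M^{j-1}={\rm rank}\,\mathcal M$. By localization this dimension is also $\dim\HH^{t/p}_*=D_p$. Hence $\ker u=0$, and $\mathcal M\to\tilde H^*(X_t)$ is onto. Dually, $\HH^t_*$ injects into equivariant homology, where the image of $\Delta$ vanishes.
\end{proof}

\subsection{Separated closed characteristics}
No finiteness is assumed in this subsection. Let $z$ be simple with isolated iterates, and write $c=\A(z^k)$. Denote by $\Pi$ the natural maps from $\tilde H_*(X_c)$ and from $H_*(X_c,X_s)$, $s<c$, to $\HH_*(z^k)$. Consider the conditions
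\begin{itemize}
\item[(a)] $\Pi$ vanishes on the kernel of $\tilde H_*(X_c)\to\tilde H_*(X_{c+\sigma})$;
\item[(b)] $\Pi:H_*(X_c,X_{c-\sigma})\to\HH_*(z^k)$ is onto.
\end{itemize}
We call $z$ {\it separated from above} if there is $\sigma>0$ such that (a) holds for every field, every $k$, and all $N$ large in terms of $k$. We define {\it separated from below} in the same way using (b). Both conditions persist when $\sigma$ is decreased.

\begin{pro}\label{cross}
A locally maximal simple closed characteristic $z$ is separated from above and from below.
\end{pro}

\begin{proof}
Let $\Gamma$ be the image of $z$ and $a=\A(z)$. Choose $\varrho>0$ such that every complete Reeb trajectory staying within distance $5\varrho$ of $\Gamma$ lies in $\Gamma$. In particular the iterates of $z$ are isolated. For a loop $x$, put $b(x)=\int H(x)$ and $\psi(x)=\max_\phi{\rm dist}(x(\phi),\Gamma)$.

\medskip
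{\bf Claim 1.} {\it There is $\delta_0>0$ such that $\|J\dot x+t\nabla H(x)\|_1\ge\delta_0$ for all $t\ge a/2$ and all smooth loops with $|b(x)-1|\le\delta_0$ and $\varrho/2\le\psi(x)\le5\varrho$.}
\medskip

Otherwise there are such $t_i,x_i$ for which this norm tends to $0$ and $b(x_i)\to1$. The total variation of $H(x_i)$ then tends to $0$, so $H(x_i)\to1$ uniformly. Reparametrize $x_i$ to have period $t_i$ and to be farthest from $\Gamma$ at time $0$. By Gronwall's inequality, a subsequence converges on compact intervals to a complete Reeb trajectory. This trajectory stays within $5\varrho$ of $\Gamma$ and is not in $\Gamma$, a contradiction.

\medskip
{\bf Claim 2.} {\it There is $\delta>0$ with the following property for every $k$ and all large $N$. If $w\in E_N$ satisfies $b(w)=1$, $|\tau(w)-ka|\le a/2$ and $\varrho\le\psi(w)\le4\varrho$, then $d\tau(w)v>\delta\|v\|_\infty$ for some $v\in E_N$.}
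\medskip

Fix $k$ and suppose the conclusion fails at $w$. Below, $O(1)$ and $o(1)$ refer to $N\to\infty$ and are uniform in $w$. Put $t=\tau(w)$, $y=y_t(w)$, $x=w+y$ and $e=\nabla G_t(w)$. By (\ref{grad}),
$$2\pi N\|y\|_2\le\|\dot y\|_2\le tL\|x\|_2 .$$
So $\|\dot y\|_2=O(1)$, and $\|y\|_\infty=o(1)$ because $y$ has only modes $|j|>N$. As $d\tau(w)v=\int\langle e,v\rangle/b(x)$, we obtain
\begin{equation}\label{dual}
\int\langle e,v\rangle\le2\delta\|v\|_\infty\qquad\mbox{for all }v\in E_N.
\end{equation}
Take $v=e$ and use $\|e\|_\infty\le\sqrt{2N+1}\|e\|_2$. This gives $\|e\|_2\le2\delta\sqrt{2N+1}$, so $\|\dot x\|_2\le3\delta\sqrt N$ for large $N$.

Let $F$ be the Fej\'er operator, with Fourier multipliers $\max\{1-|j|/N,0\}$. It is symmetric, takes values in $E_N$ and does not increase $\|\cdot\|_\infty$. So (\ref{dual}) gives $\|Fe\|_1\le2\delta$. By Parseval and Cauchy-Schwarz, every $f\in H^1$ satisfies
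$$\|f-Ff\|_2\le\frac{\|\dot f\|_2}{2\pi N},\qquad\|f-Ff\|_\infty\le\frac{\|\dot f\|_2}{\pi\sqrt N}.$$
Applying this to $x$ and $\nabla H(x)$, we find $\|Fx-w\|_\infty\le\delta$ and $\|F\nabla H(x)-\nabla H(Fx)\|_2=o(1)$. Hence $\tilde x=Fx$ satisfies $\|J\dot{\tilde x}+t\nabla H(\tilde x)\|_1\le3\delta$. This contradicts Claim 1 if $\delta$ is small in terms of $\delta_0$, $\varrho$ and $H$ alone. Claim 2 follows.

\medskip
The function $\psi$ is $1$-Lipschitz for $\|\cdot\|_\infty$. Mollifying a piecewise linear function of $\psi$, we get a smooth $\chi_0:E_N\to[0,1]$ which is $1$ on $\{\psi\le\varrho\}$, is $0$ on $\{\psi\ge4\varrho\}$, and is $\varrho^{-1}$-Lipschitz for $\|\cdot\|_\infty$. Put $\chi(w)=\chi_0(w/\sqrt{b(w)})$. On $\{b=1\}$ we have $|d\chi(w)v|\le K\|v\|_\infty$, with $K$ independent of $k$ and $N$.

Fix $0<\sigma<\min\{\delta/(2K),a/8\}$, and put $c=ka$ and $Z=Z_{z^k}$. For large $N$, the only critical circle in the band $|\tau-c|\le a/2$ on which $\chi\ne0$ is $Z$, and $\chi=1$ near $Z$. This follows from Claim 2 and the choice of $\varrho$. Let $|\eta|\le2\sigma$. By Claim 2, $\tau_\eta=\tau+\eta\chi$ has the same critical points as $\tau$ in this band. The critical values are also the same, except that $Z$ moves to $c+\eta$. The set $W=\{\tau_\eta\le c+\eta\}$ coincides with $X_c$ near $Z$.

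For (a), take a regular $t\in(c+\sigma,c+2\sigma)$, and $\eta\in(0,t-c)$ with $[c+\eta,t]\cap\Spec=\emptyset$. Then
$$X_c\subset W\subset\{\tau_\eta\le t\}\subset X_t .$$
The second inclusion is a homology isomorphism because $\tau_\eta$ has no critical value in $(c+\eta,t]$. So is the third, because $t$ is a regular value of $\tau_{\eta'}$ for all $\eta'\in[0,\eta]$. Thus $\Pi$ factors through $\tilde H_*(W)\cong\tilde H_*(X_t)$.

For (b), take a regular $s\in(c-2\sigma,c-\sigma)$, and $\eta\in(s-c,0)$ with $[s,c+\eta]\cap\Spec=\emptyset$. Now $X_s\subset\{\tau_\eta\le s\}\subset W\subset X_c$. For the same reasons,
$$H_*(W,X_s)\cong H_*(W,\{\tau_\eta\le s\})\cong\HH_*(z^k),$$
and this isomorphism factors through $\Pi$.
\end{proof}

\begin{pro}\label{jordan}
Let $n=3$, and let $z$ be simple, strongly non-degenerate and elliptic, but not irrationally elliptic. Then $z$ is separated from above or from below.
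\end{pro}

\begin{proof}
The map $P=P_z$ is not diagonalizable. So it has one $2\times2$ Jordan block at each of two non-real unit eigenvalues $\omega,\bar\omega$. Choose a $2$-homogeneous $f\ge0$, smooth off the origin, which vanishes along $z$ and whose Hessian along $z$ is positive definite on the contact hyperplanes. For small $\eta$, $z$ is a closed characteristic of $\Sigma_\eta=\{H+\eta f=1\}$, with the same period and the same contact hyperplanes. Let $P_\eta$ be its linearized Poincar\'e map.

We first show that $P_\eta$ is hyperbolic for all small $\eta$ of one sign. This is a case of the Krein-Lyubarskii theorem \cite{KL62}. Let $Pv=\omega v$ with $v\neq0$. Let $\Omega=\langle J\cdot,\cdot\rangle$, extended complex bilinearly, let $\Phi$ be the linearized flow of $H$ along $z$, and let $P'=\partial_\eta P_\eta|_{\eta=0}$. Variation of constants gives
$$\omega^{-1}\Omega(\bar v,P'v)=\Omega(\bar v,P^{-1}P'v)=\int_0^{\A(z)}\langle\Phi\bar v,f''(z)\Phi v\rangle\,dt>0.$$
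The adjugate of $P-\omega$ has rank one, and is a non-zero multiple of $\Omega(\bar v,\cdot)v$. Hence $\partial_\eta\det(P_\eta-\omega)\ne0$ at $\eta=0$.

Write $\det(P_\eta-\zeta)=\zeta^2g_\eta(\zeta+\zeta^{-1})$, where $g_\eta$ is a real monic quadratic. Then $g_0$ has the double root $r=\omega+\bar\omega$. The discriminant $g_\eta'(r)^2-4g_\eta(r)$ vanishes at $\eta=0$ and has non-zero derivative there. So it is negative for small $\eta$ of one sign, and then $P_\eta$ has no eigenvalue on the unit circle.

Fix such an $\eta$. By Proposition \ref{cross}, $z$ is separated from both sides on $\Sigma_\eta$. Each $z^k$ stays non-degenerate along the deformation from $\Sigma$ to $\Sigma_\eta$. So $Z_{z^k}$ is a non-degenerate critical circle of both $\tau$ and the function $\tau'$ defined by $\Sigma_\eta$, with the same value and the same index. One of $\tau,\tau'$ is everywhere at least the other. The negative bundle of the larger function is then a maximal negative bundle for the smaller one. Hence the inclusion of sublevel sets induces an isomorphism of the two groups $\HH_*(z^k)$, compatible with $\Pi$.

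If $\eta>0$, then $X_t\subset\{\tau'\le t\}$ for all $t$, and (a) passes from $\Sigma_\eta$ to $\Sigma$. If $\eta<0$, the inclusions are reversed, and (b) passes to $\Sigma$.
\end{proof}

\section{Maslov-type index and its recurrence}

We recall from \cite{L02} that $\mu_+(x)-\mu_-(x)=\nu(x):=\dim\ker(P_x-I)$, and that
\begin{equation}\label{mean}
\hat\mu(x)-(n-1)\le\mu_-(x)\le\mu_+(x)\le\hat\mu(x)+(n-1).
\end{equation}
Let $S^\pm_P$ denote the splitting numbers of $P\in{\rm Sp}(2n-2)$. Their values on the basic normal forms (Section 9.1 of \cite{L02}) give
\begin{equation}\label{split}
\dim\ker(P-I)-2S_P^+(1)\le n-1.
\end{equation}

\begin{thm}{\rm(Theorems 2.1 and 2.2 of \cite{LZ02})}\label{iter}
Let $\theta_1,\dots,\theta_B$ list the numbers $\theta\in(0,1)$, each repeated $S^-_{P_x}(e^{2\pi\sqrt{-1}\theta})$ times. There is an integer $A$ such that $\hat\mu(x)=A+2\sum_l\theta_l$ and
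\begin{equation}\label{formula}
\mu_-(x^m)=mA+2\sum_{l=1}^B\lceil m\theta_l\rceil-B-S^+_{P_x}(1).
\end{equation}
Moreover, $\mu_-(x^{m+1})\ge\mu_+(x^m)+\mu_-(x)-(n-1)$.
\end{thm}

From now on we make the following assumption.

\medskip
{\bf (F)} {\it The simple closed characteristics of $\Sigma$ are $x_1,\dots,x_r$.}
\medskip

Put $a_i=\A(x_i)$, and fix one $Q$ as in Proposition \ref{local}(iv) for all the $x_i$. Call $\lambda_i=\hat\mu(x_i)/a_i$ the {\it slope} of $x_i$ and of its iterates. Let $A_i,\theta_{i,l}$ be the data of Theorem \ref{iter} for $x_i$, and let $[y]$ be the integer nearest to $y$. We call $T>0$ an {\it $\ep$-return} if there are $k_i\in Q\N$ with
$$|k_ia_i-T|<\ep,\qquad|k_i\theta_{i,l}-[k_i\theta_{i,l}]|<\ep\qquad\mbox{for all }i,l.$$
A subset of $(0,\infty)$ is {\it relatively dense} if it meets every subinterval of some fixed length.

The next lemma is the form of the common index jump theorem \cite{LZ02,DLW16}, or index recurrence theorem \cite{GG20,CGG24}, that we need. Part (iii) is the symmetric choice of \cite{DLW16,HW22}, which was applied to locally maximal orbits in \cite{DQ26}.

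\begin{lem}\label{rec}
Given $R>0$, the following hold for all sufficiently small $\ep>0$.

{\rm(i)} The $\ep$-returns are relatively dense.

{\rm(ii)} Let $T$ be a large $\ep$-return. Then $T\pm\ep$ are regular. For each slope $\lambda$ there is an even integer $d_\lambda$ with $|d_\lambda-\lambda(T\pm\ep)|<1$ such that, whenever $\lambda_i=\lambda$, $m\ge1$ and $ma_i\le R+2$,
\begin{gather}
\mu_\pm(x_i^{k_i+m})=d_\lambda+\mu_\pm(x_i^m),\qquad\kappa_{d_\lambda+j}(x_i^{k_i+m})=\kappa_j(x_i^m),\label{plus}\\
\mu_+(x_i^{k_i-m})\le d_\lambda-\mu_-(x_i^m)+n-1.\label{minus}
\end{gather}

{\rm(iii)} If $x_1$ is strongly non-degenerate, the $\ep$-returns with $\mu(x_1^{k_1})\le d_{\lambda_1}$ are relatively dense.
\end{lem}

\begin{proof}
The linear flow $T\mapsto(T/(Qa_i),\,T\theta_{i,l}/a_i)_{i,l}$ on a torus returns to any neighborhood of $0$ at a relatively dense set of times. This gives (i).

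The values $T\pm\ep$ are regular once $2\ep<\min a_i$. The even integer $k_iA_i+2\sum_l[k_i\theta_{i,l}]$ equals $\lambda_iT+O(\ep)$. So it depends only on $\lambda_i$, and we call it $d_{\lambda_i}$. If $\theta_{i,l}$ is rational, then $k_i\theta_{i,l}\in\Z$. Hence for small $\ep$ and all $l$,
$$\lceil(k_i\pm m)\theta_{i,l}\rceil=[k_i\theta_{i,l}]+\lceil\pm m\theta_{i,l}\rceil .$$
Also $\nu(x_i^{k_i\pm m})=\nu(x_i^m)$. Now (\ref{formula}) and Proposition \ref{local}(iv) give (\ref{plus}). With $P=P_{x_i}$, (\ref{formula}) also gives
$$\mu_-(x_i^{k_i-m})+\mu_-(x_i^m)=d_{\lambda_i}-2S^+_P(1)-2\#\{l\mid m\theta_{i,l}\in\Z\}=d_{\lambda_i}-2S^+_{P^m}(1),$$
where the last step is Bott's formula for splitting numbers. Together with (\ref{split}) for $P^m$, this yields (\ref{minus}).

In (iii) the $\theta_{1,l}$ are irrational, and $\mu(x_1^{k_1})-d_{\lambda_1}=\sum_l{\rm sign}(k_1\theta_{1,l}-[k_1\theta_{1,l}])$. Fix one $\ep$-return $T_0$. If $\ep'$ is small enough and $T'$ is a large $\ep'$-return, then $T'+T_0$ and $T'-T_0$ are $\ep$-returns for which this sum takes opposite values. Now apply (i) to $\ep'$.
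\end{proof}

\section{Proofs of Main Theorems}

We begin with some consequences of (F), valid over every field. Put $C=C_0+1$. By Lemma \ref{bars} and (\ref{morse}), if $t>C$ is regular and $\HH^t_j\ne0$, then there are closed characteristics $x,x'$ with
\begin{equation}\label{ends}
t-C<\A(x')<t<\A(x)<t+C,\qquad\HH_j(x')\ne0,\qquad\HH_{j+1}(x)\ne0.
\end{equation}
Likewise $\dim\HH^t_*\le\sum_{t<\A(x)<t+C}\dim\HH_*(x)$ for every regular $t$. By Proposition \ref{local}(iv), only finitely many finitely generated integral modules $K_*(x)$ occur, up to shift. Hence $\dim\HH^t_*\le D$ for a constant $D$ independent of $t$ and $\F$, cf. Theorem C of \cite{CGG26a}. So Lemma \ref{smith} applies for every $p$. For the same reason, when $p$ is large, all $\kappa_j(x)$ are the same over $\F_p$ as over $\Q$.

For large $t$, (\ref{mean}) forces $x$ and $x'$ in (\ref{ends}) to have the same slope $\lambda$, and gives
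\begin{equation}\label{degree}
|j-\lambda t|\le C_1,\qquad\mbox{and}\qquad|j-\lambda t|<n\ \mbox{ if }\lambda>0.
\end{equation}
Here $C_1$ depends only on $\Sigma$. Thus $\HH^t_*$ splits by degree into summands $\HH^t_*(\lambda)$, one for each slope. The degrees belonging to different slopes are at a distance of order $t$.

In what follows we first choose $R>C+1$, then $\ep$ as in Lemma \ref{rec}, then a prime $p$, and finally a large $\ep$-return $T$. We always put $s=T+\ep$, and $t$ denotes a regular value in $(T+R,T+R+1)$.

\subsection{Proof of Theorem \ref{T4}}

\begin{lem}\label{step}
Given $R$ and $\ep$, let $p$ be a large prime. There are arbitrarily large $\ep$-returns $T$ for which, over $\F_p$, we have $\dim\HH^s_*=D_p$ and
\begin{equation}\label{jump}
\dim\HH^t_j-\dim\HH^s_j=\sum_{s<\A(x)<t}\big(\kappa_{j-1}(x)-\kappa_{j+1}(x)\big)\qquad\mbox{for all }j.
\end{equation}
\end{lem}

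\begin{proof}
Let $\ell$ be such that every interval of length $\ell$ contains an $\ep$-return. For large $p$, an interval of length $(r+1)(\ell+R+3)$ contains at most $r$ points of $p\Spec$. The intervals $p^qI$ of Lemma \ref{smith} become arbitrarily long as $q$ grows. So there are arbitrarily large $\ep$-returns with $[T,T+R+1]\subset p^qI\setminus p\Spec$. No orbit with period in this interval has multiplicity divisible by $p$.

Let $c\in\Spec\cap(s,t)$ and $V=\bigoplus_{\A(x)=c}\HH_*(x)$, and let $\partial:V\to\HH^{c^-}_{*-1}$ be the connecting map. Since $\dim\HH^{c^-}_*=\dim\HH^{c^+}_*$, the kernel of $\partial$ has half the dimension of $V$. It contains $\Delta V$ by Lemma \ref{smith}(ii). By Proposition \ref{local}, $\Delta V$ also has half the dimension of $V$. Hence $\ker\partial=\Delta V$.

So in degree $j$, passing $c$ creates $\sum\kappa_{j-1}(x)$ dimensions and kills $\sum\kappa_{j+1}(x)$ dimensions, where the sums are over $\A(x)=c$. Summing over $c$ gives (\ref{jump}).
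\end{proof}

{\bf Proof of (i).} Suppose $x_i$ has a visible iterate and $\lambda=\lambda_i\le0$. Summing (\ref{jump}) over the degrees belonging to $\lambda$ shows that $\HH^s_*(\lambda)$ and $\HH^t_*(\lambda)$ have the same dimension $D'\le D$. Now multiply (\ref{jump}) by $j$ and sum over the same degrees. By (\ref{degree}),
$$2\sum_x\sum_j\kappa_j(x)\le\lambda(t-s)D'+2C_1D'\le2C_1D,$$
where $x$ runs over the orbits of slope $\lambda$ with period in $(s,t)$. The visible iterates of $x_i$ include a whole residue class mod $Q$. So the left side is at least $2(R-1)/(Qa_i)-2$, which is a contradiction for large $R$.

\medskip
{\bf Proof of (ii).} Let $M^\lambda_j$ be the contribution of slope $\lambda$ to $M_j$. By (i) and (\ref{ends}), only positive slopes contribute to $M_j$ or to $\HH^s_*$. Fix $j_0>n$. Choose $R$ so large that $\lambda(R-1)>j_0+n+1$ for all positive slopes $\lambda$, and that every orbit of positive slope with $\mu_-\le j_0+1$ has period less than $R-1$.

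Let $\lambda>0$ and $|j|\le j_0$. Then $\HH^t_{d_\lambda+j}=0$ by (\ref{degree}). So (\ref{jump}) and (\ref{plus}) give, over $\F_p$,
\begin{equation}\label{key}
\dim\HH^s_{d_\lambda+j}=M^\lambda_{j+1}-M^\lambda_{j-1}.
\end{equation}
The left side is non-negative, and by (\ref{degree}) it vanishes for $|j|>n$. As $j_0$ is arbitrary, $M_j\le M_{j+2}$ for all $j$, with equality for $j\ge n$.

By (i) and (\ref{mean}), $M_j=0$ for $j\le1-n$. Sum (\ref{key}) over $\lambda$ and $|j|\le n$ with signs $(-1)^{j-n}$. The Euler characteristic gives $M_{n+1}-M_n=1$, which completes (ii).

The same sum without signs gives $D_p=M_{n+1}+M_n$. Rational Betti numbers do not exceed those mod $p$, so we also obtain
\begin{equation}\label{dimbound}
\dim_\Q\HH^{t'}_*\le2M_n+1\qquad\mbox{for every regular }t'.
\end{equation}

\medskip
{\bf Proof of (iii).} Let $j_*$ be the least degree with $M_{j_*}\ne0$, and suppose $j_*\le\min\{j,n\}$. If $M_{j_*+1}\ne0$, then (ii) gives $M_j\ne0$. So $M_{j_*+1}=0$. Over $\Q$, Proposition \ref{local} then gives $\HH_{j_*+1}(x)=\Delta\HH_{j_*}(x)$ for every $x$.

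Fix a small $t_0>0$ and put $U^{t'}_*=H_*(X_{t'},X_{t_0};\Q)$. These groups vanish in degrees below $j_*$. The connecting maps commute with $\Delta$ up to sign, so all maps $\HH_{j_*+1}(x)\to U^{c^-}_{j_*}$, $c=\A(x)$, are zero. Hence the maps $U^{t'}_{j_*}\to U^{t''}_{j_*}$, $t'<t''$, are injective, and these groups are non-zero for large $t'$.

On the other hand, $\HH^{t_0}_{j_*-1}=0$ by (\ref{small}), so $\HH^{t'}_{j_*}\to U^{t'}_{j_*}$ is onto. By Lemma \ref{bars}, $U^{t'}_{j_*}\to U^{t''}_{j_*}$ is then zero for $t''\ge t'+C$. This is a contradiction.

\medskip
{\bf Proof of (iv).} Simple orbits are good, so by (iii) they have index at least $n+1$. By the last inequality of Theorem \ref{iter}, so do their iterates. \qed

\subsection{Proof of Theorem \ref{T1}}
By Theorem \ref{T4}(i) and Proposition \ref{local}(i), the index gap $j$ satisfies $M_j=0$. So Theorem \ref{T4}(iii) gives
\begin{equation}\label{low}
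M_i=0\qquad\mbox{for all }i\le2.
\end{equation}
The simple orbit underlying a hyperbolic one is strongly non-degenerate and locally maximal. So it suffices to derive a contradiction from the following assumption.

\medskip
{\bf (F1)} {\it The orbit $x_1$ is strongly non-degenerate and locally maximal.}
\medskip

Since $x_1$ is visible, $\lambda=\lambda_1>0$. We work over $\F_2$, because the even iterates of $x_1$ need not be good. Let $\sigma$ be given by Proposition \ref{cross}. Choose $R$ with $\lambda(R-1)>j+n+1$, and $\ep<\sigma/2$. Write $d=d_\lambda$. By Lemma \ref{rec}(iii) there is a large $\ep$-return $T$ with
$$[T-1,T+R+1]\subset2^qI,\qquad\mu(x_1^{k_1})\le d,$$
where $I$ is as in Lemma \ref{smith} for $p=2$.

\medskip
{\bf Claim 1.} {\it $\HH^s_{i_0}\ne0$ for some $i_0$ with $d-n\le i_0\le d+1$.}

\begin{proof}
Let $c=k_1a_1$ and $\LL=\{x_1^{k_1}\}$. The group $H_*(Y_\LL,X_{c^-})\cong\HH_*(x_1^{k_1})$ is two dimensional. If the map from $\tilde H_*(Y_\LL)$ to it were zero, we would have $\dim\tilde H_*(Y_\LL)=D_2-2$, contrary to Lemma \ref{smith}(i).

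In the notation preceding (\ref{partial}), the subset $\{\tau-\eta\chi\le c-\eta\}$ of $Y_\LL$ has the same homology as $Y_\LL$. It lies in $X_c$ and coincides with $X_c$ near the critical circle of $x_1^{k_1}$. So there is $\xi\in\tilde H_{i_0}(X_c)$ with $\Pi\xi\ne0$, where $i_0$ is $\mu(x_1^{k_1})$ or $\mu(x_1^{k_1})+1$. As $c<s<c+\sigma$, the image of $\xi$ in $\HH^s_{i_0}$ is non-zero by Proposition \ref{cross}.
\end{proof}

{\bf Claim 2.} {\it $\HH^s_i=0$ whenever $d-\sqrt T\le i<d+j$ and $i\equiv j+1$ mod $2$.}

\begin{proof}
For a space $Y$, let $B(Y)$ be the sum of $\dim\tilde H_i(Y)$ over these $i$. Let $c\in\Spec\cap(s,t)$. By (\ref{plus}) and the gap, every orbit of period $c$ and slope $\lambda$ has either $\mu_+<d+j$ or $\mu_->d+j$. Let $\LL$ be the set of those of the first kind.

The group $\tilde H_*(Y_\LL)$ has the same Euler characteristic as $\HH^{c^-}_*$. By Lemma \ref{smith}(i), its total dimension is at least that of $\HH^{c^-}_*$. Hence its dimension in each parity is at least that of $\HH^{c^-}_*$. By (\ref{partial}), the two groups can differ only in degrees between $d-\sqrt T$ and $d+j$. Since $d$ is even, it follows that $B(Y_\LL)\ge B(X_{c^-})$.

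The remaining orbits of period $c$ and slope $\lambda$ have local homology in degrees at least $d+j+1$. Attaching them changes homology only in degrees at least $d+j$. Orbits of other slopes affect only degrees at a distance of order $T$ from $d$. So $B(X_{c^+})=B(Y_\LL)$.

Therefore $B(X_s)\le B(X_t)$. Finally $B(X_t)=0$, by (\ref{degree}) and the choice of $R$.
\end{proof}

Since $j\ge2$, we have $i_0<d+j$. By Claim 2, $i_0\equiv j$ mod $2$, so $i_0\le d+j-2$. By Claim 2 again, $\HH^s_{i_0\pm1}=0$ over $\F_2$. By the universal coefficient theorem, the integral homology of $X_s$ then has no $2$-torsion in degrees $i_0-1$ and $i_0$. So Claim 1 gives $\HH^s_{i_0}\ne0$ over $\Q$ as well.

Now apply (\ref{ends}) over $\Q$. It gives an orbit $x$ with period in $(s,s+C)$ and $\HH_{i_0+1}(x)\ne0$, which must have slope $\lambda$. By Proposition \ref{local}(i) and (\ref{plus}),
$$M_{i_0-d}+M_{i_0-d+1}>0.$$
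As $i_0-d+1\le2$, this contradicts (\ref{low}). \qed

\subsection{Proof of Theorem \ref{T2}}
The following lemma holds for all $n\ge2$.

\begin{lem}\label{nosep}
Assume {\rm(F)}, and that $n$ is an index gap. A simple closed characteristic $z$ with a visible iterate is separated neither from above nor from below.
\end{lem}

\begin{proof}
We work over $\Q$. By Theorem \ref{T4}, $M_j=1$ for $j=n+1,n+3,\dots$, and $M_j=0$ otherwise. So a visible orbit has $\hat\mu>0$ and $\mu_+\ge n+1$. By the gap, it has $\mu_-\ge n+1$.

By (\ref{dimbound}) and the Euler characteristic, every $\HH^{t'}_*$ is one dimensional, in a degree of the parity of $n$. The exact sequence of $(X_{c^+},X_{c^-})$ now shows that each $c\in\Spec$ is the period of at most one visible orbit. If there is none, $\HH^{c^-}_*\to\HH^{c^+}_*$ is an isomorphism. If there is one, this map is zero and the degree goes up by $2$.

We claim that the periods of the visible orbits are not all commensurable. Otherwise they lie in $a_0\N$ for some $a_0>0$. Take $T$ as in the proof of Theorem \ref{T4}(ii), with $2\ep<a_0$. By (\ref{key}), $\HH^{T+\ep}_*$ lies in degree $d_\lambda+n$ for some slope $\lambda$, over $\F_p$ and hence over $\Q$. At most one visible orbit has period in $(T-\ep,T+\ep)$, so $\HH^{T-\ep}_*$ lies in degree $d_\lambda+n$ or $d_\lambda+n-2$.

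By (\ref{ends}), there is then a visible orbit $x_i^{k_i-m}$ of slope $\lambda$, with $m\ge1$ and $ma_i\le R+2$, such that $\mu_+(x_i^{k_i-m})\ge d_\lambda+n-3$. Since $\gcd(k_i-m,Q)=\gcd(m,Q)$, the orbit $x_i^m$ is visible too, so $\mu_-(x_i^m)\ge n+1$. Then (\ref{minus}) gives $\mu_+(x_i^{k_i-m})\le d_\lambda-2$. This forces $n\le1$, and the claim is proved.

So there is a simple orbit $y$ with a visible iterate and with $\A(y)/\A(z)\notin\Q$. The visible iterates of $y$, and those of $z$, include a whole residue class mod $Q$. Hence the differences $c'-c$ are dense in $\R$, where $c=\A(z^k)$ and $c'=\A(y^l)$ run over the periods of visible iterates. Let $\sigma>0$.

Choose first $c'\in(c,c+\sigma)$. Then $\tilde H_*(X_c)\to\tilde H_*(X_{c+\sigma})$ is zero, while $\Pi:\tilde H_*(X_c)\to\HH_*(z^k)$ is not. So (a) fails.

Choose next $c'\in(c-\sigma,c)$. Then $\tilde H_*(X_{c-\sigma})\to\HH^{c^-}_*$ is zero. So the connecting map $\HH_*(z^k)\cong H_*(X_c,X_{c^-})\to\HH^{c^-}_{*-1}$ vanishes on the image of $H_*(X_c,X_{c-\sigma})$. This connecting map is non-zero, so (b) fails.
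\end{proof}

Let $\Sigma$ be as in Theorem \ref{T2}. By Theorem \ref{T4}(iv) it is dynamically convex, so $3$ is an index gap. Corollary B of \cite{CGG26b} states that a non-degenerate dynamically convex star-shaped hypersurface in $\R^6$ with finitely many simple closed characteristics has exactly three, and that they are elliptic. Each of the three is visible. If one of them were not irrationally elliptic, Proposition \ref{jordan} would contradict Lemma \ref{nosep}. \qed

\subsection{Proof of Theorem \ref{T3}}
Suppose a visible closed characteristic is locally maximal. Its underlying simple orbit has the same image, so it is separated from both sides by Proposition \ref{cross}. This contradicts Lemma \ref{nosep}. \qed

\end{document}
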